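\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

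\begin{document}

\title[The limit formula for Hardy sequences of different growth]
{A short proof of the limit formula for Hardy sequences of different growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Frantzikinakis identifies the mean limit of multiple ergodic
averages of commuting transformations along Hardy sequences of different
growth. We give a short self-contained proof that uses no uniformity
seminorms, characteristic factors, degree lowering, or nilmanifolds. A time
shift moves the vector of derivatives of the iterates by a unipotent matrix,
and the Mautner phenomenon turns this symmetry into translation invariance of
the limit. The argument also allows an iterate to be repeated. In particular,
for any number of commuting transformations and any positive non-integer $c$,
the averages along $[n^c]$ and along $n$ have the same limit.
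\end{abstract}

\subjclass[2020]{Primary: 37A44; Secondary: 37A30, 28D05}
\keywords{Multiple ergodic averages, Hardy field, invariant mean,
Mautner phenomenon.}

\maketitle

\section{Introduction}

Multiple ergodic averages entered combinatorics with Furstenberg's proof of
Szemer\'edi's theorem \cite{Fu77} and its multidimensional and polynomial
extensions \cite{FuK78,BL96}. When several commuting transformations are
involved, their limits are hard to identify, even in cases where they are known
to exist \cite{Ta08,Wa12}. In \cite{Fr15}, Frantzikinakis found a family of
sparse iterates for which there is a complete answer. For example, if
$c_1,\ldots,c_\ell>0$ are distinct and none is an integer, then
\begin{equation}\label{E:powers}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N
T_1^{[n^{c_1}]}f_1\cdots T_\ell^{[n^{c_\ell}]}f_\ell
=\E(f_1|\cI_{T_1})\cdots\E(f_\ell|\cI_{T_\ell})
\end{equation}
in $L^2(\mu)$. He proved this for a wide class of Hardy field functions, and
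deduced from it a multidimensional Szemer\'edi theorem along these sequences.

We know of two routes to his theorem. The original one uses two inductions
based on van der Corput's lemma to control the averages by Gowers--Host--Kra
seminorms. It then invokes the Host--Kra structure theorem \cite{HK05} and
equidistribution results on nilmanifolds \cite{Fr09,GT12}. The second route
replaces these last two tools by Boshernitzan's equidistribution theorem
\cite{Bos94} and the joint ergodicity criterion of Frantzikinakis and Kuca
\cite{FK22}, which is proved by degree lowering, following \cite{Pe19,Fr21}.
Seminorm estimates are still needed as input. Donoso, Koutsogiannis, Kuca, Sun,
and Tsinas \cite{DKKST24} obtained a considerably more general theorem in this
way. These developments are surveyed in \cite{Ku26}.

The proof given here needs none of this machinery. Its only outside ingredients
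are textbook facts: the Riesz representation theorem, weak-$*$ compactness, the
mean ergodic theorem, and Weyl's criterion. Instead of bounding an average by a
seminorm of one of its functions, we pass to a flow and show that every multiple
correlation function has the same mean along the iterates, and their
derivatives, as it has on the whole space. This assertion has no non-degeneracy
hypotheses to keep track of, and one short induction proves it and identifies
the limit at the same time.

\section{Main results}

\subsection{The setting}
By a \emph{system} $(X,\cX,\mu,T_1,\ldots,T_k)$ we mean commuting invertible
measure preserving transformations of a probability space. A \emph{Hardy field}
is a field of germs at $+\infty$ of real functions that is closed under
differentiation.

\begin{definition}
A function $a\colon[c,\infty)\to\R$ belongs to the class $\cG$ if there is an
integer $d\geq0$, called its \emph{degree}, such that
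$$
|a(t)|/(t^d\log t)\to\infty\quad\text{and}\quad a(t)/t^{d+1}\to0
\qquad(t\to\infty).
$$
Functions $a_1,\ldots,a_\ell$ have \emph{different growth rates} if $a_i/a_j$
tends to $0$ or to $\pm\infty$ whenever $i\neq j$.
\end{definition}

\subsection{The limit formula}
Our goal is the following result, which is Theorem~2.3 of \cite{Fr15}. There the
Hardy field is assumed to be translation invariant; we do not need this.

\begin{theorem}[Frantzikinakis]\label{T:Main}
Suppose that $a_1,\ldots,a_\ell\in\cG$ lie in one Hardy field and have different
growth rates. If $(X,\cX,\mu,T_1,\ldots,T_\ell)$ is a system and
$f_1,\ldots,f_\ell\in L^\infty(\mu)$, then
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{i=1}^\ell T_i^{[a_i(n)]}f_i
=\prod_{i=1}^\ell\E(f_i|\cI_{T_i})\quad\text{in }L^2(\mu).
$$
\end{theorem}

It takes no extra work to let several transformations share an iterate.

\begin{theorem}\label{T:Repeat}
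Let $a_1,\ldots,a_\ell$ be as in Theorem~\ref{T:Main} and let
$i_1,\ldots,i_k\in\{1,\ldots,\ell\}$. If $(X,\cX,\mu,T_1,\ldots,T_k)$ is a system
and $f_1,\ldots,f_k\in L^\infty(\mu)$, then
\begin{equation}\label{E:repeat}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{j=1}^kT_j^{[a_{i_j}(n)]}f_j
=\lim_{R\to\infty}\frac1{R^\ell}\sum_{0\leq m_1,\ldots,m_\ell<R}\
\prod_{j=1}^kT_j^{m_{i_j}}f_j,
\end{equation}
where the first limit exists in the norm of $L^2(\mu)$ and the second exists
weakly.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:Main} from Theorem~\ref{T:Repeat}]
Take $k=\ell$ and $i_j=j$. The average on the right of \eqref{E:repeat} is then
the product of the uniformly bounded averages $\frac1R\sum_{m=0}^{R-1}T_i^mf_i$,
and the mean ergodic theorem applies to each of them.
\end{proof}

The second limit in \eqref{E:repeat} also exists in norm \cite{Ta08,Au10}, but we
do not use this. For $\ell=1$, Theorem~\ref{T:Repeat} answers Problem~2 of
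\cite{Fr15} for functions in $\cG$, and for $a_1(t)=t^c$ it gives Conjecture~1 of
\cite{FK25}. In \cite{FK25} this identity is proved for two transformations and
weak limits, for a class of functions larger than $\cG$.

\subsection{Key ingredients and proof plan}
Consider $a(t)=t^{3/2}$ and $y(n)=(a(n),a'(n))$. Then $y(n+1)=Ay(n)+o(1)$, where
$A(y_0,y_1)=(y_0+y_1,y_1)$. So averaging along $y(n)$ is asymptotically invariant
under $A$. We want to show that, on multiple correlation functions of flows, it
is also invariant under all translations of $\R^2$. We use four ingredients.

\medskip\noindent\emph{Uniqueness of the mean} (Section~\ref{S:Corr}). All
translation invariant means agree on correlation functions. This is a weak form
of the convergence theorems of Tao \cite{Ta08} and Austin \cite{Au10}. We include
a proof of a few lines. It is a stripped-down form of Walsh's argument
\cite{Wa12}, in the version with couplings due to Austin \cite{Au15}, and uses
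the self-joinings of \cite{Fu77}.

\medskip\noindent\emph{The Mautner phenomenon} (Lemma~\ref{L:Mautner}). The
matrix $A^h$ sends the tiny vector $(0,s/h)$ to $(s,s/h)$. Hence, in a continuous
unitary representation, invariance under $A$ forces invariance under translations
of the first coordinate. This classical argument goes back to \cite{Ma57}.

\medskip\noindent\emph{Slow variation} (Lemma~\ref{L:Sym}). The remaining
coordinate $a'(n)$ changes slowly, and is handled by the integration by parts
behind Fej\'er's equidistribution theorem \cite{KN74}.

\medskip\noindent\emph{An induction} (Section~\ref{S:Ind}). To relate an average
to a unitary representation, we need the result for its self-correlations. A
simple form of Bergelson's PET induction \cite{Be87} provides this.

\medskip
Derivatives of Hardy field functions, and the unipotent dynamics they generate,
have been used before, for instance in \cite{BMR20,Fr22}. Austin \cite{Au13}
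proved additional invariance of limit joinings for polynomial flows by PET
induction. Removing integer parts with a suspension flow, as we do in
Section~\ref{S:Proof}, is a standard device; see \cite{BKQW05,Ko18}. What we
believe to be new is the use of the Mautner phenomenon in the inductive step
(Proposition~\ref{P:Step}), together with the rescaling of derivatives in
Section~\ref{S:Jets}. We do not recover the results of \cite{DKKST24,FK25} for
functions outside $\cG$, such as $t^2+t^{1/2}$.

\subsection{Notational conventions}
We write $Tf=f\circ T$, and $\cI_T$ for the $\sigma$-algebra of $T$-invariant
sets. Integer and fractional parts are denoted by $[t]$ and $\{t\}$, and are
taken coordinatewise for vectors. The letters $V,W,Z$ denote finite dimensional
real vector spaces. For a map $u$ on $V$ we set $(\tau_zu)(y)=u(y+z)$, and we
call $u$ \emph{$W$-invariant} if $\tau_zu=u$ for all $z\in W$. The abbreviation
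BUC stands for bounded and uniformly continuous. The finitely many $n$ for which
a summand is undefined are left out of all averages.

From now on $a_1,\ldots,a_\ell$ are as in Theorem~\ref{T:Main}, their degrees are
$d_1,\ldots,d_\ell$, and $\ba=(a_1,\ldots,a_\ell)$. We also fix $k\in\N$.

\section{Background material}

\subsection{Hardy fields}
The next lemma contains all that we use about the iterates.

\begin{lemma}\label{L:Hardy}
Let $b_i=a_i^{(d_i+1)}$.
\begin{enumerate}[label=(\roman*)]
\item Each $b_i$ is eventually monotone, $b_i(t)\to0$, and $t|b_i(t)|\to\infty$.
\item The functions can be numbered so that, whenever $i<j$, either
$b_j/b_i\to0$, or $b_j/b_i$ has a finite limit and $d_j<d_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
A non-zero element of a Hardy field is invertible, so its sign is eventually
constant. Applying this to derivatives, we see that every element is eventually
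monotone and has a limit in $[-\infty,\infty]$. We use l'H\^opital's rule in the
following form: if $|g|\to\infty$, $g'$ is eventually non-zero, and $f'/g'$ has a
limit in $[-\infty,\infty]$, then $f/g$ has the same limit.

Since $a_i$ is not a polynomial, $b_i\neq0$. As $(1/b_i)'$ has a limit, so does
$1/(tb_i)$, and hence so does $tb_i$. Applying the rule $d_i+1$ times gives
$$
\lim b_i=(d_i+1)!\,\lim\frac{a_i(t)}{t^{d_i+1}}=0,\qquad
\lim tb_i=d_i!\,\lim\frac{a_i(t)}{t^{d_i}\log t}=\pm\infty.
$$
This proves (i). By integration, $|a_i^{(r)}|\to\infty$ for $0\leq r\leq d_i$. So
if $i\neq j$ and $d_i=d_j$, the rule also gives
$\lim b_j/b_i=\lim a_j/a_i\in\{0,\pm\infty\}$. To get (ii), list the $b_i$ by
decreasing growth rate, and break ties by decreasing $d_i$.
\end{proof}

We assume throughout that the numbering is as in (ii).

\subsection{Invariant means}
A \emph{mean} on $V$ is a positive linear functional $\theta$ on the complex BUC
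functions on $V$ with $\theta(1)=1$. We also write $\theta_yF(y)$ for
$\theta(F)$. It is \emph{invariant} if $\theta(\tau_zF)=\theta(F)$ for all $F$ and
$z$. Every weak-$*$ cluster point, as $R\to\infty$, of the averages over
$[0,R]^{\dim V}$ is an invariant mean. If $u$ is a BUC map from $V$ to a Hilbert
space, we define the vector $\theta(u)$ by
$\ip{\theta(u)}{g}=\theta_y\ip{u(y)}{g}$. Its norm is at most
$\sup_y\norm{u(y)}$.

\section{Correlation functions and their mean}\label{S:Corr}

A \emph{flow} is a continuous action $(T^t)_{t\in\R^k}$ on a compact metric space
$X$, together with an invariant Borel probability measure $\mu$. A \emph{form} on
$V$ is a linear map $V\to\R^k$.

\begin{definition}
Let $S$ be a set of forms on $V$. An \emph{$S$-product} is a map
$w\colon V\to L^2(\mu)$ given by
$$
w(y)=\prod_{j=1}^pT^{L_jy}f_j,
$$
where the flow is arbitrary, $p\geq0$, $f_j\in L^\infty(\mu)$, and $L_j\in S$,
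with repetitions allowed. We let $\cC(S)$ be the linear span of the functions
$y\mapsto\int w(y)\,d\mu$, taken over all flows and all $S$-products. When $S$
consists of all forms, we speak of \emph{products} and \emph{correlation
functions}.
\end{definition}

Since $\norm{T^tf-f}_{L^2(\mu)}\to0$ as $t\to0$, products and correlation
functions are BUC. Since $T^{Ly}$ preserves $\mu$, we have
\begin{equation}\label{E:translate}
\cC(S+L)=\cC(S)\quad\text{for every form }L.
\end{equation}
Averaging out a variable creates no new forms:

\begin{lemma}\label{L:Joining}
Let $L_1,\ldots,L_p$ be forms on $V$, let $K_1,\ldots,K_p$ be forms on $Z$, and
let $\theta$ be a mean on $Z$. For every flow and all $f_j\in L^\infty(\mu)$, the
function
$$
y\mapsto\theta_z\int\prod_{j=1}^pT^{L_jy+K_jz}f_j\,d\mu
$$
belongs to $\cC(\{L_1,\ldots,L_p\})$.
\end{lemma}

\begin{proof}
By the Riesz representation theorem, there is a probability measure $\lambda$ on
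$X^p$ such that
$$
\int\Phi\,d\lambda=\theta_z\int\Phi(T^{K_1z}x,\ldots,T^{K_pz}x)\,d\mu(x),
\qquad\Phi\in C(X^p).
$$
Its marginals are $\mu$. As the maps $T^t$ commute, it is invariant under the
diagonal action $T^t\times\cdots\times T^t$, so we have a flow on $X^p$. By
bounded approximation in $L^1(\mu)$, the formula extends to
$\Phi=g_1\otimes\cdots\otimes g_p$ with $g_j\in L^\infty(\mu)$. Taking
$g_j=T^{L_jy}f_j$, we see that our function equals
$\int\prod_jf_j(T^{L_jy}x_j)\,d\lambda(x_1,\ldots,x_p)$, as required.
\end{proof}

\begin{lemma}\label{L:Unique}
Any two invariant means $\theta,\theta'$ on $V$ agree on correlation functions.
\end{lemma}

\begin{proof}
We show by induction on $|S|$ that they agree on $\cC(S)$ for finite $S$. If $S$
is empty, then $\cC(S)$ consists of constants. Otherwise, by \eqref{E:translate}
we may assume that $0\in S$. Let $S'=S\setminus\{0\}$. Then $\cC(S)$ is spanned
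by the functions $\int f\cdot w(y)\,d\mu$, where $w$ is an $S'$-product. So it
suffices to show that $g=\theta(w)$ and $g'=\theta'(w)$ are equal.

By invariance of $\theta$,
$$
\ip{w(y)}{g}=\theta_z\ip{w(y)}{w(y+z)},
$$
and this function of $y$ lies in $\cC(S')$ by Lemma~\ref{L:Joining}. By the
induction hypothesis, $\theta$ and $\theta'$ agree on it, which means that
$\ip{g}{g}=\ip{g'}{g}$. By symmetry $\ip{g}{g'}=\ip{g'}{g'}$. Hence
$\norm{g-g'}^2=0$.
\end{proof}

We fix an invariant mean on each vector space and denote it by $M$. For
correlation functions $F$ on the appropriate spaces, we have
\begin{gather}
M(F\circ B)=M(F)\quad\text{if $B$ is linear and onto},\label{E:onto}\\
M_yM_zF(y,z)=M_zM_yF(y,z)=M(F),\label{E:Fubini}\\
M(F)=\lim_{R\to\infty}\frac1{R^{\dim V}}\int_{[0,R]^{\dim V}}F(y)\,dy.
\label{E:cubes}
\end{gather}
Indeed, every expression in \eqref{E:onto} and \eqref{E:Fubini}, and every
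cluster point in \eqref{E:cubes}, is an invariant mean evaluated at $F$, so
Lemma~\ref{L:Unique} applies. The same identities hold for products $w$, with a
weak limit in \eqref{E:cubes}, because $\ip{w(\cdot)}{g}$ is a correlation
function for every $g\in L^\infty(\mu)$.

\section{The vector of derivatives}\label{S:Jets}

From now on, $V$ is the space with basis $e_{i,r}$, where $1\leq i\leq\ell$ and
$0\leq r\leq d_i$. Define a nilpotent map $D$ on $V$ by $De_{i,0}=0$ and
$De_{i,r}=e_{i,r-1}$ for $r\geq1$, and let $A=\exp D$. For $0\leq i\leq\ell$, let
$W_i$ be the span of all basis vectors other than the $e_{j,d_j}$ with $j>i$.
Thus
$$
W_0\subset W_1\subset\cdots\subset W_\ell=V.
$$
For $q\in\N$ let
$$
y_q(t)=\sum_{i=1}^\ell\sum_{r=0}^{d_i}q^r\,a_i^{(r)}(t)\,e_{i,r}.
$$
For a BUC map $u$ from $V$ to a Hilbert space, we set
$$
\rho(u)=\limsup_{q\to\infty}\,\limsup_{N\to\infty}
\norm{\frac1N\sum_{n=1}^Nu(y_q(n))}.
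$$
This is a seminorm, and $\rho(u)\leq\sup_y\norm{u(y)}$.

\begin{remark}
The parameter $q$ separates derivatives of different orders that have the same
growth. For example, if $a_1(t)=t^{5/2}$ and $a_2(t)=t^{3/2}+t$, then
$a_2(n)-\frac25a_1'(n)$ is always an integer, so a non-trivial character of $V$
is constant along $y_1(n)$. Letting $q\to\infty$ removes such coincidences.
\end{remark}

\begin{lemma}\label{L:Sym}
Let $u$ be a BUC map from $V$ to a Hilbert space.
\begin{enumerate}[label=(\roman*)]
\item We have $\rho(u\circ A-u)=0$.
\item If $1\leq i\leq\ell$, $u$ is $W_{i-1}$-invariant, and $z\in W_i$, then
$\rho(\tau_zu-u)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix $q$. Since all $b_j$ tend to $0$, Taylor's formula gives
$y_q(n+q)=Ay_q(n)+o(1)$. Replacing $n$ by $n+q$ changes an average of length $N$
by $O(q/N)$, and the claim follows.

(ii) We may assume that $z=se_{i,d_i}$ with $s\in\R$. Convolving $u$ with a
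smooth bump function of small support changes it uniformly little and keeps it
$W_{i-1}$-invariant. So we may also assume that $u$ has a bounded continuous
derivative. Let
$$
g=\tau_zu-u,\qquad G(y)=\int_0^su(y+re_{i,d_i})\,dr.
$$
Both maps are bounded, $W_{i-1}$-invariant, and have bounded derivatives. If
$\partial_j$ denotes differentiation in the direction $e_{j,d_j}$, then
$\partial_iG=g$. Modulo $W_{i-1}$ we have
\begin{equation}\label{E:speed}
y_q'(t)=\sum_{j\geq i}q^{d_j}b_j(t)\,e_{j,d_j}.
\end{equation}
So for $t\geq t_0$, with $t_0$ large, the chain rule gives
$$
g(y_q(t))=\frac1{q^{d_i}b_i(t)}\,\frac{d}{dt}G(y_q(t))
-\sum_{j>i}q^{d_j-d_i}\,\frac{b_j(t)}{b_i(t)}\,(\partial_jG)(y_q(t)).
$$
By Lemma~\ref{L:Hardy}(i), $1/|b_i|$ is increasing, and integration by parts
bounds the integral of the first term over $[t_0,N]$ by
$2\sup\norm{G}/|b_i(N)|=o(N)$. By Lemma~\ref{L:Hardy}(ii), the norm of the sum
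has upper limit at most $C/q$ as $t\to\infty$, with $C$ independent of $q$.
Therefore
$$
\limsup_{N\to\infty}\norm{\frac1N\int_{t_0}^Ng(y_q(t))\,dt}\leq\frac Cq.
$$
By \eqref{E:speed}, the derivative of $g(y_q(t))$ tends to $0$, so the integral
can be replaced by the sum over $n\leq N$. Now let $q\to\infty$.
\end{proof}

The directions in $W_0$ are handled by the Mautner phenomenon.

\begin{lemma}\label{L:Mautner}
Let $(\tau_z)_{z\in V}$ be a strongly continuous unitary representation, and let
$\sigma$ be a unitary operator with $\tau_z\sigma=\sigma\tau_{Az}$ for all
$z\in V$. If $\sigma\phi=\phi$, then $\tau_z\phi=\phi$ for all $z\in W_0$.
\end{lemma}

\begin{proof}
The function $\Delta(z)=\norm{\tau_z\phi-\phi}$ is continuous, even, and
subadditive. Moreover
$\Delta(Az)=\norm{\sigma\tau_{Az}\phi-\sigma\phi}=\Delta(z)$. Fix $i$. We show by
induction on $r$ that $\Delta(se_{i,r})=0$ for $0\leq r<d_i$ and $s\in\R$. For
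$h\in\N$ let $z_h=(s/h)e_{i,r+1}$. Then
$$
A^hz_h=z_h+se_{i,r}+z_h',
$$
where $z_h'$ lies in the span of $e_{i,0},\ldots,e_{i,r-1}$, and is $0$ if $r=0$.
Thus $\Delta(z_h')=0$, and
$\Delta(se_{i,r})\leq\Delta(A^hz_h)+\Delta(z_h)=2\Delta(z_h)$. This tends to $0$
as $h\to\infty$.
\end{proof}

\section{The induction}\label{S:Ind}

\begin{definition}
A set $S$ of forms on $V$ is \emph{good} if $\rho(F-M(F))=0$ for all
$F\in\cC(S)$. We write $SA=\{LA\colon L\in S\}$.
\end{definition}

The empty set is good. By \eqref{E:translate}, translates of good sets are good.
Also, a set is good if and only if all its finite subsets are good.

\subsection{Adding one form}
The following proposition is the heart of the proof.

\begin{proposition}\label{P:Step}
Suppose that $S$ is good and $SA=S$. Then $\rho(w-M(w))=0$ for every $S$-product
$w$. Consequently, $S\cup\{0\}$ is good.
\end{proposition}

\begin{proof}
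The second assertion follows from the first by the Cauchy--Schwarz inequality,
since $\cC(S\cup\{0\})$ is spanned by the functions $\int f\cdot w(y)\,d\mu$. To
prove the first, fix $w$ and its flow.

\smallskip\noindent\textbf{Step 1: A unitary representation.}
Let $\cU$ be the linear span of the maps $V\to L^2(\mu)$ of the form
$$
u(y)=M_{z\in Z}\prod_{j=1}^pT^{L_jy+K_jz}f_j,
$$
where $L_j\in S$, $f_j\in L^\infty(\mu)$, and the space $Z$ and the forms $K_j$
on it are arbitrary. These maps are BUC, and $w\in\cU$. The space $\cU$ is
preserved by the translations $\tau_z$, which only change the $f_j$. Since
$SA=S$, it is preserved by $\sigma u=u\circ A$ and by $\sigma^{-1}$. For a
subspace $W\subset V$, it is also preserved by
$$
(P_Wu)(y)=M_{z\in W}\,u(y+z),
$$
as one sees from \eqref{E:Fubini} on replacing $Z$ by $W\times Z$. Note that
$P_Wu$ is $W$-invariant and that $P_W$ commutes with translations.

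Let $u,v\in\cU$. We apply Lemma~\ref{L:Joining} to the iterated mean over their
auxiliary variables. It shows that $\ip{u(y)}{v(y')}$ is a correlation function
of $(y,y')$, and that $\ip{u(y)}{v(y)}$ belongs to $\cC(S)$. Define
$$
(u,v)=M_y\ip{u(y)}{v(y)}.
$$
Let $\cK$ be the Hilbert space obtained from $\cU$ and this positive semidefinite
form, by factoring out the vectors of length zero and completing. The $\tau_z$
extend to a unitary representation of $V$ on $\cK$, which is strongly continuous
because the elements of $\cU$ are uniformly continuous. By \eqref{E:onto},
$\sigma$ extends to a unitary operator. We have $\tau_z\sigma=\sigma\tau_{Az}$,
since both sides send $u$ to $y\mapsto u(Ay+Az)$.

\smallskip\noindent\textbf{Step 2: Two properties of $\cK$.}
Since $S$ is good and $\norm{u(\cdot)}^2\in\cC(S)$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{E:dominate}
\rho(u)^2\leq\limsup_{q\to\infty}\,\limsup_{N\to\infty}
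\frac1N\sum_{n=1}^N\norm{u(y_q(n))}^2=(u,u),\qquad u\in\cU.
\end{equation}
Next, \eqref{E:Fubini} gives, for $u,v\in\cU$,
$$
(P_Wu,v)=M_yM_{z\in W}\ip{u(y+z)}{v(y)}=M_{z\in W}(\tau_zu,v).
$$
By continuity, the two outer terms agree for all $v\in\cK$. In particular,
\begin{equation}\label{E:project}
(P_Wu,\phi)=(u,\phi)\quad\text{if $u\in\cU$ and $\phi\in\cK$ is $W$-invariant.}
\end{equation}

\smallskip\noindent\textbf{Step 3: Invariance.}
Let $\cN=\{u\in\cU\colon\rho(u)=0\}$, a linear subspace of $\cU$. Let
$\phi\in\cK$ be orthogonal to $\cN$. We show by induction on $i$ that $\phi$ is
$W_i$-invariant.

By Lemma~\ref{L:Sym}(i), $(\sigma u-u,\phi)=0$ for all $u\in\cU$. Hence
$\sigma\phi=\phi$, and $\phi$ is $W_0$-invariant by Lemma~\ref{L:Mautner}. Now
suppose that $\phi$ is $W_{i-1}$-invariant, and write $P=P_{W_{i-1}}$. For
$u\in\cU$ and $z\in W_i$, \eqref{E:project} and Lemma~\ref{L:Sym}(ii) give
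$$
(\tau_zu-u,\phi)=(\tau_zPu-Pu,\phi)=0.
$$
So $\phi$ is $W_i$-invariant, which completes the induction.

Thus $\phi$ is $V$-invariant, and $(w-P_Vw,\phi)=0$ by \eqref{E:project}. As
$\phi\perp\cN$ was arbitrary, $w-P_Vw$ can be approximated in $\cK$ by elements
of $\cN$. By \eqref{E:dominate}, it follows that $\rho(w-P_Vw)=0$. Finally,
$P_Vw$ is the constant map $M(w)$.
\end{proof}

\subsection{Reaching all forms}

\begin{proposition}\label{P:All}
The set $\cL$ of all forms on $V$ is good.
\end{proposition}

\begin{proof}
Let $\cL_r=\{L\in\cL\colon LD^r=0\}$ for $r\geq0$, and put
$\cL_{-1}=\cL_0=\{0\}$. These subspaces increase, and $\cL_r=\cL$ for large $r$.
Since $A=\exp D$,
\begin{equation}\label{E:unipotent}
LA^{\pm1}-L\in\cL_r\quad\text{for }L\in\cL_{r+1}.
\end{equation}
Call a set $S$ \emph{$r$-stable} if $SA=S$ and $S+\cL_{r-1}=S$. It suffices to
prove the following claim and apply it to $S=\emptyset$.

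\begin{claim*}
If $r\geq0$ and $S$ is good and $r$-stable, then $S\cup\cL_r$ is good.
\end{claim*}

For $r=0$ this is Proposition~\ref{P:Step}. Assume the claim for $r$. Let $S$ be
good and $(r+1)$-stable, and let $L\in\cL_{r+1}$. The set $S-L$ is good, and it
is $r$-stable by \eqref{E:unipotent}. So $(S-L)\cup\cL_r$ is good, and hence so
is its translate $S\cup(L+\cL_r)$. By \eqref{E:unipotent}, this last set is again
$(r+1)$-stable, so the step can be repeated. In this way we can add any finite
number of elements of $\cL_{r+1}$ to $S$. Therefore $S\cup\cL_{r+1}$ is good.
\end{proof}

\section{Proof of convergence}\label{S:Proof}

\subsection{Flows}

\begin{proposition}\label{P:Flow}
For every product $w$ on $\R^\ell$ we have
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^Nw(\ba(n))=M(w)\quad\text{in }L^2(\mu).
$$
\end{proposition}

\begin{proof}
Let $\pi\colon V\to\R^\ell$ be the map that records the coefficients of
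$e_{1,0},\ldots,e_{\ell,0}$. Then $w\circ\pi$ is an $\cL$-product, and its mean
is $M(w)$ by \eqref{E:onto}. By Proposition~\ref{P:All} we may apply
Proposition~\ref{P:Step} with $S=\cL$, and we get $\rho(w\circ\pi-M(w))=0$. This
is the assertion, because $\pi(y_q(n))=\ba(n)$ for every $q$.
\end{proof}

For an integer $h\neq0$, the map $w(t)(x)=e^{2\pi\mathrm{i}h(x+t_i)}$ is a
product for a rotation flow on $\R/\Z$, and its mean is $0$. So
Proposition~\ref{P:Flow} and Weyl's criterion show that each sequence $(a_i(n))$
is equidistributed modulo $1$.

\subsection{Proof of Theorem~\ref{T:Repeat}}
We may assume that $|f_j|\leq1$. For $\bfm\in\Z^k$ write
$T^{\bfm}=T_1^{m_1}\cdots T_k^{m_k}$. The map
$x\mapsto(f_j(T^{\bfm}x))_{j,\bfm}$ takes values in a countable product of closed
discs and carries the $T_j$ to shifts. Passing to this factor, we may assume that
$X$ is a compact metric space and that the $T_j$ are homeomorphisms.

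Let $Y$ be the quotient of $X\times\R^k$ by the relation
$(x,s+\bfm)\sim(T^{\bfm}x,s)$, $\bfm\in\Z^k$. It is compact and metrizable. We
identify it with $X\times[0,1)^k$, and give it the product $\nu$ of $\mu$ and
Lebesgue measure. Translation in $s$ defines a flow on $Y$, and
$$
w(t)(x,s)=\prod_{j=1}^kf_j\big(T_j^{[t_{i_j}+s_j]}x\big),\qquad t\in\R^\ell,
$$
is a product for this flow. Its $j$-th form sends $t$ to $t_{i_j}$ times the
$j$-th basis vector of $\R^k$. Put $v(t)=\prod_{j=1}^kT_j^{[t_{i_j}]}f_j$. The
two averages in \eqref{E:repeat} are then
$$
\alpha_N=\frac1N\sum_{n=1}^Nv(\ba(n)),\qquad
\beta_R=\frac1{R^\ell}\int_{[0,R]^\ell}v(t)\,dt\qquad(N,R\in\N).
$$

For $0<\delta<1$, define a bounded operator $Q_\delta\colon L^2(\nu)\to L^2(\mu)$
by
$$
(Q_\delta g)(x)=\delta^{-k}\int_{[0,\delta)^k}g(x,s)\,ds.
$$
Both $Q_\delta w(t)$ and $v(t)$ have norm at most $1$, and they are equal unless
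$\{t_i\}\geq1-\delta$ for some $i$. By equidistribution, the $n$ for which
$t=\ba(n)$ is exceptional have upper density at most $\ell\delta$. So
Proposition~\ref{P:Flow} gives
$$
\limsup_{N\to\infty}\norm{\alpha_N-Q_\delta M(w)}_{L^2(\mu)}\leq2\ell\delta.
$$
Since $\delta$ is arbitrary, $(\alpha_N)$ is a Cauchy sequence. Its limit
$\alpha$ lies within $2\ell\delta$ of $Q_\delta M(w)$.

The exceptional $t$ also make up a proportion at most $\ell\delta$ of
$[0,R]^\ell$. So $\beta_R$ lies within $2\ell\delta$ of
$Q_\delta\big(R^{-\ell}\int_{[0,R]^\ell}w(t)\,dt\big)$, and this converges weakly
to $Q_\delta M(w)$ by \eqref{E:cubes}. Hence
$\limsup_{R}|\ip{\beta_R-\alpha}{g}|\leq4\ell\delta\norm{g}$ for every
$g\in L^2(\mu)$. Letting $\delta\to0$, we see that $\beta_R\to\alpha$ weakly.
This proves Theorem~\ref{T:Repeat}, and with it Theorem~\ref{T:Main}. \qed

\end{document}
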